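\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\sgn}{sgn}

\title{Topology does not bound the volume of embedded minimal hypersurfaces in the round five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

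\begin{document}
\maketitle

\begin{abstract}
In a closed three-manifold of positive Ricci curvature, the topology of an embedded minimal surface bounds its area, by a theorem of Choi and Wang. In this paper, we prove that this fails in every ambient dimension larger than three, and that it fails even in a round sphere. More specifically, the round five-sphere contains closed embedded minimal hypersurfaces of arbitrarily large volume and Morse index, all isotopic to the Clifford hypersurface $S^1\times S^3$.

The examples consist of many nearly parallel sheets. We choose the symmetry group so that all the necks between two consecutive sheets form a single connected orbit, and this prevents the topology from growing.
\end{abstract}

\section*{Basic notation}

We denote by:
\begin{itemize}
\item $S^1=\R/2\pi\Z$ the circle, with coordinate $\theta$.
\item $S^2$ the unit sphere, with gradient $\nabla$, Laplacian $\Delta$ and area form $dA$.
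\item $(\sigma,\phi)$ the Mercator coordinates on $S^2$, in which $g_{S^2}=\sech^2\sigma\,(d\sigma^2+d\phi^2)$ and the equator is $\{\sigma=0\}$.
\item $R_\theta$ the rotation $(\sigma,\phi)\mapsto(\sigma,\phi+\theta)$ of $S^2$.
\item $\Gamma\cong\Z_2\times\Z_2$ the group generated by the reflections $\sigma\mapsto-\sigma$ and $\phi\mapsto-\phi$.
\item $P_j$ the point $(\sigma,\phi)=(0,j\pi)$, for $j\in\Z$. It depends only on the parity of $j$ and is fixed by $\Gamma$.
\end{itemize}

\section{Context and results}

The complexity of a minimal hypersurface can be measured by its topology, by its volume or by its Morse index, and it is a basic problem to decide which of these controls the others. For surfaces in three-manifolds, the answer depends on the ambient curvature. We refer to Franz's thesis \cite[Part I]{Fra22} for a systematic comparison, and to \cite{Can26} for recent linear estimates in terms of the index.

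Here we are concerned with the implication from topology to volume. In a closed three-manifold of positive \emph{Ricci} curvature, Choi--Wang \cite{CW83} bounded the area of a closed embedded minimal surface in terms of its topology. Their estimate underlies the compactness theorem of Choi--Schoen \cite{CS85}, and both were extended to the free boundary case by Fraser--Li \cite{FL14}. Positive \emph{scalar} curvature is not enough, as shown by Colding--De Lellis \cite{CD05} and, with boundary, by Carlotto--Franz \cite{CF20}.

The argument of Choi--Wang has two steps. The first is a lower bound on the first Laplace eigenvalue of the hypersurface, valid in all dimensions. The second is the Yang--Yau inequality \cite{YY80}, which is only available for surfaces. This leaves the following problem.

\begin{question*}
Let $M^n$ be a closed manifold of positive Ricci curvature with $n\ge4$, for instance a round sphere. Is the volume of a closed embedded minimal hypersurface of $M$ bounded in terms of its diffeomorphism type?
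\end{question*}

It has long been known that \emph{smooth compactness} fails in higher dimension: Hsiang \cite{Hsi83,Hsi87} found infinite sequences of embedded minimal hypersurfaces of fixed topology in round spheres. However, those sequences converge to singular hypersurfaces and have bounded volume. Many further examples with controlled topology are now known, see for instance \cite{Tom87,CS23,FT26,WWZ26} and the recent solution of the spherical Bernstein problem in odd dimensions \cite{QWZ26}. There are also infinite families in which the topology varies \cite{KZ24,Ko25}, and min-max theory produces hypersurfaces of large volume without prescribing their topology \cite{CM21}. To our knowledge, no sequence with fixed topology and unbounded volume was known in any closed manifold of positive Ricci curvature.

\subsection{Topology does not bound volume and index}

We answer the question in the negative. Let $C=S^1(1/2)\times S^3(\sqrt3/2)$ be the Clifford hypersurface of the unit sphere $S^5$.

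\begin{alphatheorem}[Topology $\not\Rightarrow$ volume and index in $S^5$]\label{thm:A}
For every integer $N\ge2$ and every sufficiently large integer $q$, the round sphere $S^5$ contains a smooth, closed, connected, embedded minimal hypersurface $M_{N,q}$ with the following properties.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item If $N$ is odd, $M_{N,q}$ is isotopic to $C$. If $N$ is even, it is diffeomorphic to $S^1\times S^1\times S^2$.
\item The Morse index of $M_{N,q}$ is at least $N-1$.
\item As $q\to\infty$, $M_{N,q}$ converges as a varifold to $C$ with multiplicity $N$.
\end{enumerate}
In particular, a single isotopy class contains embedded minimal hypersurfaces of arbitrarily large volume and index.
\end{alphatheorem}

\begin{alphatheorem}[All ambient dimensions]\label{thm:B}
For every $n\ge4$ there is a closed Einstein manifold $M^n$ of positive Ricci curvature containing a sequence of mutually isotopic, closed, connected, embedded minimal hypersurfaces whose volume and Morse index tend to infinity. One can take $S^2\times S^2$ for $n=4$, the round $S^5$ for $n=5$, and $S^2\times S^2\times S^{n-4}$ for $n\ge6$.

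Such a sequence also exists in every ellipsoid of $\R^5$ with semiaxes $(1,1,1,B,B)$ and $B^2>5/2$, hence in a four-sphere of positive sectional curvature.
\end{alphatheorem}

\begin{remark*}
For fixed $N$, Theorem \ref{thm:A} shows a loss of compactness different from Hsiang's: topology and volume stay bounded and the limit is smooth, but it is attained with multiplicity.
\end{remark*}

\begin{remark*}
We do not settle the question for the \emph{round} spheres $S^n$ with $n=4$ or $n\ge6$. See also the end of Section \ref{sec:examples}.
\end{remark*}

\subsection{The choice of the symmetry group}

Our guide is the principle of \cite[Part II]{Fra22}: the group is a parameter of the construction, and one selects it so that it dictates the topology. The free boundary surfaces obtained there, following Carlotto--Franz--Schulz \cite{CFS22}, are modelled on three parallel discs, joined at alternating positions along the equator by an orbit of ribbons. As the dihedral group grows, the ribbons fill the equator and the surfaces converge to a triple disc. The genus grows as well, because the orbit has more and more components.

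With one more dimension, an orbit can become dense in a hypersurface while staying connected. On $S^2\times S^1$ we replace the finite rotation group by the screw motion that turns $S^2$ exactly $q$ times while going once around $S^1$. The orbit of an equatorial point is a single helix, which fills the equatorial torus as $q\to\infty$. The action is free, and its quotient is a two-sphere. So if we join $N$ copies of $S^2\times S^1$ in a chain, with one helical neck between consecutive copies, the quotient is a connected sum of $N$ two-spheres. This is again a two-sphere, whatever $N$ and $q$ are.

To state the general result, let $a,b,w$ be smooth positive functions on $I=(-t_0,t_0)$, and consider
\[
Y=I\times S^2\times S^1,\qquad g_Y=dt^2+a(t)^2g_{S^2}+b(t)^2d\theta^2 .
\]
The \emph{$w$-volume} of a hypersurface of $Y$ is the integral of $w(t)$ over it, and its critical points are called \emph{$w$-minimal}. The slice $\{t\}\times S^2\times S^1$ has $w$-volume $8\pi^2v(t)$, where $v:=wa^2b$. We assume the following property.
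\begin{description}
\item[$(\mathfrak S)$] It holds $v'(0)=0$, and $V:=-a(0)^2v''(0)/v(0)$ satisfies $0<V<2$.
\end{description}
This means that the slice $\Sigma_0:=\{t=0\}$ is $w$-minimal and unstable, while each of the two halves cut out by its equatorial torus is strictly stable. Given a surface $S\subset I\times S^2$, we set
\[
\Sigma_q(S):=\{(t,R_{q\theta}p,\theta)\ :\ (t,p)\in S,\ \theta\in S^1\}\subset Y .
\]

\begin{alphatheorem}\label{thm:C}
Assume $(\mathfrak S)$ and fix $N\ge2$. For every sufficiently large integer $q$ there is a smooth embedded two-sphere $S\subset I\times S^2$ such that $\Sigma_q(S)$ is $w$-minimal. Moreover:
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item If $N$ is odd, $\Sigma_q(S)$ is isotopic to $\Sigma_0$. If $N$ is even, $S$ bounds a ball.
\item The Morse index of $\Sigma_q(S)$ for the $w$-volume is at least $N-1$.
\item As $q\to\infty$, $\Sigma_q(S)$ converges as a varifold to $\Sigma_0$ with multiplicity $N$.
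\end{enumerate}
\end{alphatheorem}

Unlike in \cite{Fra22}, we obtain the critical point by gluing and not by min-max, and we owe several ideas to earlier work. The reduction to the orbit space is due to Hsiang--Lawson \cite{HL71}; circle actions with three-dimensional quotient were recently used in \cite{WWZ26,Wan26}. Modelling the sheets on Green functions of the Jacobi operator is Kapouleas's linearized doubling \cite{Kap17}, which followed Kapouleas--Yang \cite{KY10}. Stacks with any number of sheets, and balancing conditions of the kind we meet below, appear in the work of Wiygul \cite{Wiy20} and of Carlotto--Schulz--Wiygul \cite{CSW25}. In those three-dimensional constructions the topology necessarily diverges.

We give a complete proof, which does not rely on those gluing theorems. It is short because the necks turn out to be exponentially small in $q$, so that every linear estimate may lose a power of $q$.

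\subsection{Structure of the paper}

Section \ref{sec:setting} reduces the problem to $I\times S^2$. In Section \ref{sec:blocks} we build an approximate solution, and in Section \ref{sec:perturb} we correct it. Section \ref{sec:top} completes the proof of Theorem \ref{thm:C}, and Section \ref{sec:examples} derives Theorems \ref{thm:A} and \ref{thm:B}.

\section{Setting description}\label{sec:setting}

In this section, we write down the reduced equation and record its structure. Until the end of Section \ref{sec:top}, the data $a,b,w,N$ are fixed, $(\mathfrak S)$ holds and $q$ is large. After multiplying $g_Y$ and $w$ by constants, which does not change $V$, we can assume that $a(0)=v(0)=1$. We use the large parameter
\[
\lambda:=\bigl(1+q^2/b(0)^2\bigr)^{1/2}.
\]
Constants $C,c>0$ never depend on $q$. We write $X=O(X')$ if $|X|\le CX'$, and
\[
X\lesssim X'\quad\text{if}\quad X\le C\lambda^cX' .
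\]

\subsection{The reduced functional}

Let $2\pi E(S)$ be the $w$-volume of $\Sigma_q(S)$. The weighted mean curvature of $\Sigma_q(S)$ is invariant under the screw motion. Hence $\Sigma_q(S)$ is $w$-minimal if and only if $S$ is a critical point of $E$. Note that $E$ is $\Gamma$-invariant.

If $S$ is a graph $t=u(p)$, then $\Sigma_q(S)$ is the graph of $(p,\theta)\mapsto u(R_{-q\theta}p)$, so
\begin{equation}\label{eq:E}
E(S)=\int v(u)\sqrt{1+a(u)^{-2}|\nabla u|^2+q^2b(u)^{-2}(\partial_\phi u)^2}\;dA .
\end{equation}
We define $\cM(u)$ by writing the first variation of \eqref{eq:E} as $-\int\cM(u)\,\dot u\,dA$. By $(\mathfrak S)$ we have $\cM(0)=0$, and the linearization of $\cM$ at $0$ is
\begin{equation}\label{eq:L}
L=\Delta+(\lambda^2-1)\partial_\phi^2+V
=\cosh^2\sigma\Bigl[\partial_\sigma^2+\bigl(\lambda^2-(\lambda^2-1)\tanh^2\sigma\bigr)\partial_\phi^2+V\sech^2\sigma\Bigr].
\end{equation}

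\begin{remark*}
In a fixed atlas of $S^2$, the ellipticity ratio of $L$ and the derivatives of its coefficients are $\lesssim1$. For operators with this property, the interior $L^p$ and Schauder estimates hold with constants $\lesssim 1$. Indeed, it suffices to apply the standard estimates on balls of radius $\lambda^{-c}$, after a linear change of variables.
\end{remark*}

\subsection{Coordinates around the necks}

Around $P_j$ we use the coordinates and the radius
\[
x=(x_1,x_2):=\bigl(\sigma,(\phi-j\pi)/\lambda\bigr),\qquad r=r_j:=|x|,\qquad\text{where }|\phi-j\pi|\le\pi .
\]
We write $D$ for derivatives in $x$. The discs $\{r_0\le1/\lambda\}$ and $\{r_1\le1/\lambda\}$ are disjoint. In these coordinates, $E/\lambda$ is the area functional of the metric
\[
\gamma=\frac{v\sech^2x_1}{a_1a_2}\bigl(dt^2+a_1^2dx_1^2+a_2^2dx_2^2\bigr),\qquad
a_1=\frac{a}{\cosh x_1},\qquad \frac1{a_2^{2}}=\frac1{\lambda^{2}}\Bigl(\frac{\cosh^2x_1}{a^2}+\frac{q^2}{b^2}\Bigr).
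\]
This follows from \eqref{eq:E} for nonvertical tangent planes, and by continuity for the others. The metric $\gamma$ is Euclidean at $(x,t)=0$, and near that point its derivatives are bounded independently of $q$. Let $\cM_0(u)=\operatorname{div}\bigl(Du/\sqrt{1+|Du|^2}\bigr)$ be the Euclidean minimal surface operator.

\begin{lemma}\label{lem:structure}
Assume that $|u|\le t_0/2$.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item Where $|\nabla u|\le1$, the difference $\cM(u)-Lu$ is a finite sum of terms of the types
\[
u^2,\qquad u\,\nabla u,\qquad\nabla u\,\nabla u,\qquad u\,\nabla^2u,\qquad\nabla u\,\nabla u\,\nabla^2u .
\]
\item Where $r\le1/\lambda$ and $|Du|\le1$, the difference $\sech^2x_1\,\cM(u)-\cM_0(u)$ is a finite sum of terms of the types
\[
u,\qquad x_1Du,\qquad Du\,Du,\qquad u\,D^2u,\qquad x_1^2D^2u .
\]
\end{enumerate}
In both cases the coefficients are smooth functions of the point, of $u$ and of its gradient, and they are $\lesssim1$ together with their derivatives of any fixed order.
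\end{lemma}

\begin{proof}
The operator $\cM$ is quasilinear, so Taylor's formula gives (1), except possibly for a term $\nabla u\,\nabla^2u$. That term is absent because the integrand in \eqref{eq:E} is even in $\nabla u$.

For (2), write $E/\lambda=\int F(x_1,u,Du)\,dx$. The function $F(x_1,u,\xi)$ is even in $x_1$ and even in $\xi$. Moreover $F(0,0,\xi)=\sqrt{1+|\xi|^2}$, and $F_u(x_1,0,0)=0$ since $v'(0)=0$. Now
\[
\sech^2x_1\,\cM(u)=F_{\xi\xi}\cdot D^2u+F_{\xi u}\cdot Du+F_{\xi_1x_1}-F_u .
\]
The first summand differs from $\cM_0(u)$ by terms $u\,D^2u$ and $x_1^2D^2u$. The second is of type $Du\,Du$, the third is of type $x_1Du$, and the last is a sum of terms $u$ and $Du\,Du$.
\end{proof}

For a function $f$ defined near $P_j$, we write $f=\cO(X)$ if the $C^{2,1/2}$ norm of $f$ on unit balls in the polar coordinates $(\log r,\vartheta)$ is $\lesssim X$.

\section{The building blocks}\label{sec:blocks}

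In this section, we construct the sheets, choose the sizes of the necks, and assemble them into an embedded sphere.

\subsection{Equivariant spectrum of the slice}

\begin{lemma}\label{lem:inverse}
The operator $L$ is invertible on $S^2$. For all $\Lambda\ge2$ and $f\in L^2(S^2)$, it holds
\[
\|L^{-1}f\|_{L^\infty}\le C\bigl(\log\Lambda\,\|f\|_{L^1}+\Lambda^{-1}\|f\|_{L^2}\bigr).
\]
\end{lemma}

\begin{proof}
The spherical harmonic $Y_{lm}$ is an eigenfunction of $L$ with eigenvalue $V-l(l+1)-(\lambda^2-1)m^2$. Since $0<V<2$, this number has modulus at least $c(l+1)^2$. Recall that $\sum_m|Y_{lm}|^2=(2l+1)/4\pi$. By the Cauchy--Schwarz inequality, the modes $l\le\Lambda$ contribute at most $C\sum_{l\le\Lambda}(l+1)^{-1}\|f\|_{L^1}$ to $|L^{-1}f|$. The others contribute at most $C\bigl(\sum_{l>\Lambda}(l+1)^{-3}\bigr)^{1/2}\|f\|_{L^2}$.
\end{proof}

Let $G_j$ be the solution of $LG_j=2\pi\lambda\,\delta_{P_j}$, where the Dirac mass is taken with respect to $dA$. By uniqueness, $G_j$ is $\Gamma$-invariant and $G_{j+1}=G_j\circ R_\pi$.

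\begin{lemma}\label{lem:green}
There is a bounded continuous function $g(\sigma)$, independent of $q$, such that $g\ge g(0)>0$ and
\begin{equation}\label{eq:Gglobal}
G_j=\lambda g(\sigma)+\log\min\{\lambda r_j,1\}+O(1)\quad\text{on }S^2 .
\end{equation}
Moreover, on $\{r_j\le1/\lambda\}$ we have
\begin{equation}\label{eq:Glocal}
G_j=\log r+\alpha+\cO(r^{3/2}),\qquad G_{j\pm1}=\beta+\cO(r^{3/2}),
\end{equation}
where the constants $\alpha,\beta$ satisfy
\begin{equation}\label{eq:alphabeta}
\alpha=\lambda g(0)+\log\lambda+O(1),\qquad\beta=\lambda g(0)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
We can take $j=0$. Expand $G_0=\lambda g(\sigma)+\sum_{m\ge1}g_m(\sigma)\cos m\phi$. By \eqref{eq:L}, $g$ is the bounded solution of $g''+V\sech^2\sigma\,g=\delta_0$, so it is even and independent of $q$. The first Dirichlet eigenvalue of a hemisphere is $2>V$, hence the maximum principle holds there for $\Delta+V$. Thus $g$ has everywhere the sign of $g(0)$. Integrating the equation gives $V\int g\sech^2\sigma\,d\sigma=1$, so $g>0$. Then $g$ is concave and bounded on $\{\sigma>0\}$, and therefore $g\ge g(0)$.

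For $m\ge1$, the function $g_m$ tends to zero at infinity and solves $g_m''-W_mg_m=2\lambda\delta_0$, where
\[
W_m=m^2\lambda^2-m^2(\lambda^2-1)\tanh^2\sigma-V\sech^2\sigma\ \ge\ \tfrac12m^2\lambda^2\sech^2\sigma .
\]
The function $-m^{-1}e^{-m\lambda|\sigma|}$ solves the same equation with $m^2\lambda^2$ in place of $W_m$. So $d_m:=g_m+m^{-1}e^{-m\lambda|\sigma|}$ is $C^2$, and for $\lambda\ge4$
\[
|d_m''-W_md_m|\le m^{-1}(m^2\lambda^2\sigma^2+2)e^{-m\lambda|\sigma|}\le Cm^{-1}\sech^2\sigma .
\]
Evaluating at the extrema of $d_m$, we get $|d_m|\le Cm^{-3}\lambda^{-2}$. Summing over $m$ gives
\[
G_0=\lambda g(\sigma)+\log\bigl|1-e^{-\lambda|\sigma|+i\phi}\bigr|+O(\lambda^{-2}),
\]
which implies \eqref{eq:Gglobal}.

In the coordinates $x$, the bracket in \eqref{eq:L} equals $\Delta_x-(1-\lambda^{-2})\tanh^2x_1\,\partial_{x_2}^2+V\sech^2x_1$, and $dA=\lambda\,dx$ at the origin. Hence $f:=G_0-\log r$ satisfies $Lf=O(1+|\log r|)$ on $\{r\le2/\lambda\}$, with no Dirac mass. Also $|f|\lesssim1$ by \eqref{eq:Gglobal}. The $W^{2,4}$ estimate then shows that the interior $C^{1,1/2}$ norm of $f$ is $\lesssim1$. By symmetry $Df(0)=0$, so $|f-\alpha|\lesssim r^{3/2}$ with $\alpha:=f(0)$. Rescaled Schauder estimates on annuli give the first part of \eqref{eq:Glocal}. The second part follows in the same way, with $\beta:=G_1(P_0)$. Finally, \eqref{eq:alphabeta} is a consequence of \eqref{eq:Gglobal}.
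\end{proof}

\subsection{Balancing the necks}

The common scale of the necks is
\[
\eps:=2\exp\bigl(\beta\cos(\pi/N)-\alpha\bigr).
\]
By \eqref{eq:alphabeta}, we have $\log(1/\eps)=\lambda g(0)(1-\cos(\pi/N))+\log\lambda+O(1)$. We shall constantly use two consequences:
\begin{equation}\label{eq:small}
|\log\eps|\lesssim1,\qquad\text{and}\qquad\lambda^c\eps^s\to0\ \text{ as }q\to\infty,\ \text{ for all }c,s>0 .
\end{equation}

\begin{lemma}\label{lem:balance}
Set $\tau_0=\tau_N=0$. There exist $\tau_1,\dots,\tau_{N-1}\in[\eps\sin(\pi/N),\,\eps/\sin(\pi/N)]$ such that
\begin{equation}\label{eq:balance}
2\tau_j\bigl(\alpha+\log(\tau_j/2)\bigr)=\beta(\tau_{j-1}+\tau_{j+1})\qquad\text{for }j=1,\dots,N-1 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\tau_j=\eps e^{\xi_j}\sin(j\pi/N)$, with $\xi\in[0,\xi_*]^{N-1}$ and $\xi_*:=-\log\sin(\pi/N)$. By the definition of $\eps$, equation \eqref{eq:balance} says that
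\[
\Phi_j(\xi):=2\xi_j+2\log\sin\frac{j\pi}N+\beta\Bigl(2\cos\frac\pi N-\frac{\tau_{j-1}+\tau_{j+1}}{\tau_j}\Bigr)
\]
vanishes. The last parenthesis is zero when all the $\xi_i$ are equal. Hence it is nonpositive if $\xi_j=0$ and nonnegative if $\xi_j=\xi_*$. Since $\beta>0$, we get $\Phi_j\le0$ on the face $\{\xi_j=0\}$ and $\Phi_j\ge0$ on the face $\{\xi_j=\xi_*\}$. The Poincar\'e--Miranda theorem provides a common zero. (For $N=2$ the cube is a point, which is a solution.)
\end{proof}

We fix such $\tau_j$ and define the sheets and the heights of the necks by
\[
u_i:=\tau_{i-1}G_{i-1}-\tau_iG_i\quad(1\le i\le N),\qquad h_j:=\tfrac12\beta(\tau_{j-1}-\tau_{j+1})\quad(1\le j\le N-1).
\]
Note that $|h_j|\lesssim\eps$. By \eqref{eq:Glocal} and \eqref{eq:balance}, near $P_j$ it holds
\begin{equation}\label{eq:match}
u_{j+1}=h_j+\tau_j\log\frac{2r}{\tau_j}+\cO(\eps r^{3/2}),\qquad u_j=h_j-\tau_j\log\frac{2r}{\tau_j}+\cO(\eps r^{3/2}).
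\end{equation}

\subsection{The initial surface}

In the coordinates around $P_j$, consider the catenoid
\[
K_j:=\{(x,t)=(\tau_j\cosh\zeta\,e^{i\vartheta},\ h_j+\tau_j\zeta)\ :\ \zeta\in\R,\ \vartheta\in S^1\}.
\]
Its two halves are the graphs of $h_j\pm\tau_j\arccosh(r/\tau_j)$. For $r\ge2\tau_j$ these functions equal $h_j\pm\tau_j\log(2r/\tau_j)+\cO(\eps^3r^{-2})$. So, by \eqref{eq:match}, they differ from $u_{j+1}$ and $u_j$ by $\cO(\eps r^{3/2})$ when $\sqrt\eps\le r\le1/\lambda$.

For each $j=1,\dots,N-1$, we replace the graphs of $u_j$ and $u_{j+1}$ over $\{r_j\le\sqrt\eps\}$ by $K_j$. On $\{\sqrt\eps\le r_j\le2\sqrt\eps\}$ we interpolate with a fixed cutoff function of $r_j/\sqrt\eps$. We call the result $S_0$. It is $\Gamma$-invariant, and it is a connected sum of $N$ spheres, hence a sphere.

Cutting $S_0$ along the waists $\{\zeta=0\}$, we obtain $N$ graphs, of functions $\tilde u_1,\dots,\tilde u_N$. We extend $\tilde u_j$ and $\tilde u_{j+1}$ by the constant $h_j$ on $\{r_j\le\tau_j\}$, so that each $\tilde u_i$ is continuous on $S^2$.

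\begin{lemma}\label{lem:order}
For $j=1,\dots,N-1$, we have $\eps^{-1}(\tilde u_{j+1}-\tilde u_j)\to+\infty$ as $q\to\infty$, uniformly on the complement of $\{r_j<\sqrt\eps\}$.
\end{lemma}

\begin{proof}
Up to an error $O(\eps)$, passing from $u_i$ to $\tilde u_i$ amounts to replacing $\log r_k$ by $\log\max\{r_k,\tau_k\}$ in the term $\tau_kG_k$, for $k=i-1,i$. By \eqref{eq:Gglobal}, the functions $G_{j\pm1}$ are at most $\lambda g+O(1)$ even after this truncation. So, where $r_j\ge\sqrt\eps$,
\[
\tilde u_{j+1}-\tilde u_j\ge\lambda g(\sigma)(2\tau_j-\tau_{j-1}-\tau_{j+1})+2\tau_j\log\min\{\lambda r_j,1\}-C\eps .
\]
On the other hand, \eqref{eq:alphabeta} and \eqref{eq:balance} give
\[
\lambda g(0)(2\tau_j-\tau_{j-1}-\tau_{j+1})=-2\tau_j\log(\lambda\tau_j)+O(\eps),
\]
which is positive. Since $g\ge g(0)$, we conclude that $\tilde u_{j+1}-\tilde u_j\ge2\tau_j\log(\sqrt\eps/\tau_j)-C\eps$.
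\end{proof}

\section{From the initial surface to a critical point}\label{sec:perturb}

In this section, we perturb $S_0$ to a critical point of $E$. The main step is to invert the linearized operator, with a loss that is only polynomial in $\lambda$.

\subsection{The equation}

Let $\cN_j\subset S_0$ be the part of the sheets $j$ and $j+1$ lying over $\{r_j\le1/\lambda\}$, neck included. The sets $\cN_j$ are pairwise disjoint cylinders. On $\cN_j$ we use the coordinates $(\zeta,\vartheta)$ given by $x=\tau_j\cosh\zeta\,e^{i\vartheta}$, with $\zeta>0$ on the upper sheet. By \eqref{eq:small} we have $|\zeta|\lesssim1$. Where $|\zeta|\ge1$, these coordinates are uniformly equivalent to $(\log r,\vartheta)$.

We denote by $\|\cdot\|_k$ the $C^{k,1/2}$ norm on $S_0$, computed in the coordinates $(\zeta,\vartheta)$ on the cylinders $\cN_j$, and in a fixed atlas of $S^2$ outside the sets $\cN_j\cap\{r\le1/(2\lambda)\}$. On the overlaps, the two choices agree up to powers of $\lambda$. The size of the coefficients of an operator is always measured in $C^{0,1/2}$, in these charts.

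Let $\nu=(-\sech\zeta\,e^{i\vartheta},\tanh\zeta)$ be the Euclidean unit normal of the catenoid. Fix an even cutoff function $0\le\chi(\zeta)\le1$, equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. We define a transversal vector field $Z$ along $S_0$ by
\[
Z=(-1)^j\bigl(\chi\nu+(1-\chi)\sgn(\zeta)\,\partial_t\bigr)\ \text{ on }\cN_j,\qquad Z=(-1)^{i-1}\partial_t\ \text{ on the rest of sheet }i .
\]
On $\cN_j$ we have $Z\cdot\nu=(-1)^j\kappa$, where $\kappa:=\chi+(1-\chi)|\tanh\zeta|\in[\tanh1,1]$.

We also fix a $\Gamma$-invariant area form $d\mu$ on $S_0$, equal to $d\zeta\,d\vartheta$ on each $\cN_j$. Away from the waists we write $dA=\lambda\varrho^2d\mu$, so that $\varrho^2=r^2|\tanh\zeta|\sech^2x_1$ on $\cN_j$. Outside the cylinders, we choose $d\mu$ so that $\varrho$, $\varrho^{-1}$ and their derivatives are $\lesssim1$.

If $\|\varphi\|_2\le\eps^{3/2}$, then $S_\varphi:=\{y+\varphi(y)Z(y):y\in S_0\}$ is an immersed sphere. We define $\cH(\varphi)$ by writing the first variation of $\varphi\mapsto E(S_\varphi)$ as $-\lambda\int\cH(\varphi)\,\dot\varphi\,d\mu$. Since $Z$ is transversal, $S_\varphi$ is a critical point of $E$ if and only if $\cH(\varphi)=0$. On the part of sheet $i$ where $Z$ is vertical,
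\[
\cH(\varphi)=(-1)^{i-1}\varrho^2\,\cM\bigl(\tilde u_i+(-1)^{i-1}\varphi\bigr).
\]
Let $\cL$ be the linearization of $\cH$ at $0$. If we replace $E/\lambda$ by the Euclidean area and $S_0$ by $K_j$, the corresponding linearization is $\varphi\mapsto\kappa J(\kappa\varphi)$, where
\[
J:=\partial_\zeta^2+\partial_\vartheta^2+2\sech^2\zeta
\]
is the Jacobi operator of the catenoid in conformal coordinates.

\begin{lemma}\label{lem:errors}
The following estimates hold.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item $\|\cH(0)\|_0\lesssim\eps^{7/4}$.
\item On $\cN_j\cap\{r\le\eps^{1/4}\}$, the coefficients of $\cL-\kappa J\kappa$ are $\lesssim\eps^{1/2}$.
\item Outside the sets $\cN_j\cap\{r\le\eps^{3/4}\}$, the coefficients of $\cL-\varrho^2L$ are $\lesssim\eps^{1/2}$.
\item If $\|\varphi\|_2\le\eps^{3/2}$, the linearization of $\cH$ at $\varphi$ differs from $\cL$ by an operator whose coefficients are $\lesssim\eps^{1/2}$.
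\end{enumerate}
\end{lemma}

\begin{proof}
We consider three overlapping regions.

\smallskip\emph{The waists $\{|\zeta|\le3\}$.} Dilate by $1/\tau_j$ about $(0,h_j)$. The surface becomes a fixed piece of catenoid. Since $|h_j|\lesssim\eps$, the rescaled metric $\tau_j^{-2}\gamma$ differs from the Euclidean one by $\lesssim\eps$ in every $C^k$ norm. As $\cH$ scales like a length, $\cH(0)$ is $\lesssim\eps^2$ here, and the coefficients of $\cL-\kappa J\kappa$ are $\lesssim\eps$.

\smallskip\emph{The region $\{|\zeta|\ge2,\ r\le\eps^{1/4}\}$.} Here $\tilde u_i=\cO(\eps)$ and $|D\tilde u_i|\le1$. By Lemma \ref{lem:structure}(2), the operator $r^2(\sech^2x_1\,\cM-\cM_0)$ takes a value $\lesssim\eps^2+\eps r^2$ at $\tilde u_i$, and its linearization there has coefficients $\lesssim\eps+r^2$. For $r\le\sqrt\eps$ the surface is the catenoid, so $\cM_0(\tilde u_i)=0$ and $\cH(0)$ is $\lesssim\eps^2$. For $r\ge\sqrt\eps$, the function $\tilde u_i$ differs from the catenoid by $\cO(\eps r^{3/2})$. This changes the coefficients of the linearization of $r^2\cM_0$ by $\lesssim\eps$. We have proved (2), and also (1) for $r\le\sqrt\eps$.

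\smallskip\emph{The region $\{r\ge\eps^{3/4}\}$.} We include here the complement of the cylinders, where $r$ is to be read as $1$. By Lemma \ref{lem:structure}(1), the operator $\varrho^2(\cM-L)$ takes a value $\lesssim\eps^2+\eps^3r^{-2}$ at $\tilde u_i$, and its linearization there has coefficients $\lesssim\eps+\eps^2r^{-2}$. This gives (3). Moreover, $L\tilde u_i=0$ for $r\ge2\sqrt\eps$, while $\tilde u_i-u_i=\cO(\eps^{7/4})$ for $\sqrt\eps\le r\le2\sqrt\eps$. This completes (1).

\smallskip Finally, consider a unit chart of $\cN_j$ at radius $r$. After a dilation by $1/r$, we see that $\cH(\varphi)=r\,\mathcal G(\varphi/r)$, where $\mathcal G$ is a smooth quasilinear operator with bounds $\lesssim1$. The same holds outside the cylinders with $r=1$. Since $r\ge c\eps$, the linearization changes by $\lesssim\eps^{-1}\|\varphi\|_2$, which proves (4).
\end{proof}

\subsection{Equivariant nondegeneracy}

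\begin{proposition}\label{prop:linear}
For $q$ sufficiently large, every $\Gamma$-invariant $\varphi\in C^{2,1/2}(S_0)$ satisfies $\|\varphi\|_2\lesssim\|\cL\varphi\|_0$.
\end{proposition}

\begin{proof}
Set $\delta:=\|\cL\varphi\|_0+\eps^{1/4}\|\varphi\|_2$. It suffices to show that $\sup|\varphi|\lesssim\delta$. Indeed, Schauder estimates then give $\|\varphi\|_2\lesssim\delta$, and the term $\eps^{1/4}\|\varphi\|_2$ is absorbed thanks to \eqref{eq:small}. We divide the argument in three steps.

\medskip\textbf{Step 1: the necks.} On $\cN_j$ let $\psi:=(-1)^j\kappa\varphi$. Write the set $\{r\le\eps^{1/4}\}$ as $\{|\zeta|\le\zeta_*\}$. By Lemma \ref{lem:errors}(2), $J\psi$ is $\lesssim\delta$ there in $C^{0,1/2}$. Split $\psi=\psi_0(\zeta)+\psi^\perp$, where $\psi_0$ is the mean in $\vartheta$.

By $\Gamma$-invariance, $\psi^\perp$ only contains Fourier modes of order at least $2$. Hence $y(\zeta):=\|\psi^\perp(\zeta,\cdot)\|_{L^2(S^1)}$ satisfies, wherever it is positive,
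\[
y''\ge(4-2\sech^2\zeta)\,y-C\lambda^c\delta\ge2y-C\lambda^c\delta .
\]
The maximum principle gives
\[
y\lesssim\delta+\|\varphi\|_2\,\frac{\cosh(\sqrt2\,\zeta)}{\cosh(\sqrt2\,\zeta_*)} .
\]
For $r\le8\sqrt\eps$, the last quotient is $O(\eps^{\sqrt2/4})$, so $y\lesssim\delta$. By interior estimates, $\psi^\perp$ is $\lesssim\delta$ in $C^{2,1/2}$ on $\{r\le4\sqrt\eps\}$.

The radial solutions of $J\psi=0$ are spanned by $\tanh\zeta$ and $\zeta\tanh\zeta-1$. These have Wronskian $1$ and are $\lesssim1$ on $\cN_j$. We apply variation of constants to $\psi_0$, starting from $\zeta=0$. This gives numbers $A_j,B_j$, with $|A_j|+|B_j|\lesssim\|\varphi\|_2$, such that
\begin{equation}\label{eq:neck}
\bigl\|\psi-A_j\tanh\zeta-B_j(\zeta\tanh\zeta-1)\bigr\|_{C^{2,1/2}(\{r\le4\sqrt\eps\})}\lesssim\delta .
\end{equation}
The vertical displacement of sheet $i$ is $\varphi_i:=(-1)^{i-1}\varphi$. On both ends $\{|\zeta|\ge2\}$ of $\cN_j$ it equals $\psi/\tanh\zeta$. So, on the annulus $\{\sqrt\eps\le r_j\le4\sqrt\eps\}$,
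\begin{equation}\label{eq:ends}
\varphi_{j+1}=A_j+B_j\Bigl(\log\frac{2r}{\tau_j}-1\Bigr)+\cO(\delta),\qquad
\varphi_j=A_j-B_j\Bigl(\log\frac{2r}{\tau_j}-1\Bigr)+\cO(\delta).
\end{equation}

\medskip\textbf{Step 2: the sheets.} Set $B_0=B_N=0$, and on sheet $i$ define
\[
f_i:=\varphi_i-(B_{i-1}G_{i-1}-B_iG_i).
\]
By \eqref{eq:ends} and \eqref{eq:Glocal}, the logarithms cancel. On the same annulus we thus have $f_{j+1}=c_j^++\cO(\delta)$ and $f_j=c_j^-+\cO(\delta)$, where
\begin{equation}\label{eq:cpm}
\begin{aligned}
c_j^+&=A_j-B_j\bigl(1+\alpha+\log(\tau_j/2)\bigr)+\beta B_{j+1},\\
c_j^-&=A_j+B_j\bigl(1+\alpha+\log(\tau_j/2)\bigr)-\beta B_{j-1}.
\end{aligned}
\end{equation}
At each neck of sheet $i$, we replace $f_i$ by the corresponding constant on $\{r\le\sqrt\eps\}$, and we interpolate on $\{\sqrt\eps\le r\le2\sqrt\eps\}$. This defines a function $\hat f_i$ on all of $S^2$.

By Lemma \ref{lem:errors}(3) and the estimates on the annuli, $|L\hat f_i|\lesssim\delta r^{-2}$ on the cylinders for $r\ge\sqrt\eps$, and $|L\hat f_i|\lesssim\delta$ outside the cylinders. On the inner discs, $|L\hat f_i|=V|c_j^\pm|\lesssim\|\varphi\|_2\le\delta/\eps$. Since $|\log\eps|\lesssim1$, it follows that
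\[
\|L\hat f_i\|_{L^1}\lesssim\delta,\qquad\|L\hat f_i\|_{L^2}\lesssim\eps^{-1/2}\delta .
\]
Lemma \ref{lem:inverse} with $\Lambda=1/\eps$ now yields
\begin{equation}\label{eq:fi}
\sup|\hat f_i|\lesssim\delta,\qquad\text{and in particular}\qquad|c_j^\pm|\lesssim\delta .
\end{equation}

\medskip\textbf{Step 3: the balancing condition.} Write $B_j=\tau_j\eta_j$, with $\eta_0=\eta_N=0$. Subtracting the two equations in \eqref{eq:cpm} and using \eqref{eq:balance}, we find
\[
c_j^--c_j^+=2\tau_j\eta_j+\beta\tau_{j-1}(\eta_j-\eta_{j-1})+\beta\tau_{j+1}(\eta_j-\eta_{j+1}).
\]
Choose $j\in\{1,\dots,N-1\}$ maximizing $|\eta_j|$. Since $\beta>0$, the three terms on the right have the same sign, so $\tau_j|\eta_j|\lesssim\delta$. The neck sizes are mutually comparable, hence $|B_k|\lesssim\delta$ for all $k$. Then \eqref{eq:cpm} gives $|A_k|\lesssim\delta$ as well. We conclude that $|\varphi|\lesssim\delta$, on the necks by \eqref{eq:neck} and on the sheets by \eqref{eq:fi}.
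\end{proof}

\begin{proposition}\label{prop:solution}
For $q$ sufficiently large, there is a smooth $\Gamma$-invariant function $\varphi$ on $S_0$ such that $\cH(\varphi)=0$ and $\|\varphi\|_2\le\eps^{3/2}$.
\end{proposition}

\begin{proof}
The operator $\cL$ is elliptic, self-adjoint with respect to $d\mu$, and commutes with $\Gamma$. By Proposition \ref{prop:linear}, it is therefore an isomorphism between the $\Gamma$-invariant subspaces of $C^{2,1/2}$ and $C^{0,1/2}$, and its inverse has norm $\lesssim1$.

Consider $T(\varphi):=\varphi-\cL^{-1}\cH(\varphi)$ on the ball of $\Gamma$-invariant functions with $\|\varphi\|_2\le\eps^{3/2}$. By Lemma \ref{lem:errors}(1) and (4), we have $\|T(0)\|_2\lesssim\eps^{7/4}$, and the Lipschitz constant of $T$ is $\lesssim\eps^{1/2}$. By \eqref{eq:small}, $T$ is a contraction of the ball into itself. Its fixed point solves $\cH(\varphi)=0$, and it is smooth by elliptic regularity.
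\end{proof}

\section{Controlling the topology}\label{sec:top}

In this section, we prove that $S:=S_\varphi$, with $\varphi$ given by Proposition \ref{prop:solution}, has the properties stated in Theorem \ref{thm:C}. We already know that $S$ is an immersed sphere and that $\Sigma_q(S)$ is $w$-minimal.

\begin{lemma}\label{lem:embedded}
For $q$ sufficiently large, $S$ is embedded.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:order} and the shape of the catenoids, we have $\tilde u_1\le\dots\le\tilde u_N$ on $S^2$, and $\tilde u_{j+1}-\tilde u_j\ge c\eps$ outside $\{r_j\le2\tau_j\}$. Since $P_{j\pm1}\ne P_j$, Lemma \ref{lem:order} also shows that nonconsecutive graphs are everywhere separated by an arbitrarily large multiple of $\eps$.

It follows that, after a dilation by $1/\tau_j$ about $(0,h_j)$, the surface $S_0$ coincides with the standard catenoid in any fixed ball when $q$ is large. The rescaled perturbation tends to zero in $C^2$, so $S$ is embedded in such a ball. Outside these balls, $S$ is obtained by moving the sheets vertically by at most $\eps^{3/2}$, and the sheets are at least $c\eps$ apart.
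\end{proof}

\begin{lemma}\label{lem:isotopy}
If $N$ is even, $S$ bounds a ball. If $N$ is odd, $\Sigma_q(S)$ is isotopic to $\Sigma_0$.
\end{lemma}

\begin{proof}
Regard $I\times S^2$ as a spherical shell in $\R^3$. By Alexander's theorem, every smooth embedded two-sphere in $\R^3$ bounds a ball \cite[Theorem 1.1]{Hat}. Hence $S$ bounds a ball in the shell if it does not separate the two ends, and otherwise it is isotopic to $\{0\}\times S^2$. The vertical segment over a pole of $S^2$ crosses $S$ transversally exactly $N$ times. So $S$ separates the ends if and only if $N$ is odd. In that case we apply $\Sigma_q$ to the isotopy, noting that $\Sigma_q(\{0\}\times S^2)=\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The hypersurface $\Sigma_q(S)$ is the image of $S\times S^1$ under the diffeomorphism $(t,p,\theta)\mapsto(t,R_{q\theta}p,\theta)$ of $Y$. So it is embedded by Lemma \ref{lem:embedded}, and (1) is Lemma \ref{lem:isotopy}.

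The piece $\{|\zeta|\le3\}$ of the catenoid is strictly unstable, because the Jacobi field $\zeta\tanh\zeta-1$ vanishes on two circles in its interior. After rescaling, each neck of $S$ converges smoothly to the catenoid, and $\gamma$ converges to the Euclidean metric. So, for $q$ large, each of the $N-1$ necks supports a variation on which the second variation of $E$ is negative. These variations have disjoint supports and induce variations of $\Sigma_q(S)$, which proves (2).

The parts of the necks with $r\le2\sqrt\eps$ contribute $\lesssim\eps$ to $E(S)$. The rest of $\Sigma_q(S)$ consists of $N$ graphs over $\Sigma_0$, with $C^1$ norm $\lesssim\sqrt\eps$, each defined outside a set of volume $\lesssim\eps$. Thanks to \eqref{eq:small}, this proves (3).
\end{proof}

\section{Construction of the counterexamples}\label{sec:examples}

It remains to check property $(\mathfrak S)$ in the ambient manifolds of Theorems \ref{thm:A} and \ref{thm:B}. Note that $V=-a^2(\log v)''$, evaluated at the critical point of $v$.

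\begin{proof}[Proof of Theorem \ref{thm:A}]
Write the points of $S^5\subset\mathbb C\times\mathbb C^2$ near $C$ as $(\sin s\,e^{i\theta},\cos s\,z)$, with $z\in S^3$ and $s=\pi/6+t$. The round metric is $dt^2+\sin^2s\,d\theta^2+\cos^2s\,g_{S^3}$. The Hopf action on $z$ is free and isometric, and the quotient of the unit sphere $S^3$ is a two-sphere of radius $1/2$. We thus obtain a Riemannian submersion $\Pi$ from a neighborhood of $C$ onto $Y$, with
\[
a=\tfrac12\cos s,\qquad b=\sin s,\qquad\text{and fibres of length}\quad w=2\pi\cos s .
\]
The volume of $\Pi^{-1}(\Sigma)$ equals the $w$-volume of $\Sigma$, and its mean curvature is constant along the fibres. So $\Pi^{-1}(\Sigma)$ is minimal whenever $\Sigma$ is $w$-minimal, and its index is at least that of $\Sigma$.

The function $v$ is a constant multiple of $\cos^3s\sin s$, which is critical at $s=\pi/6$. There we have
\[
a^2=\frac3{16},\qquad(\log v)''=-\frac3{\cos^2s}-\frac1{\sin^2s}=-8,\qquad\text{hence}\qquad V=\frac32 .
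\]
So $(\mathfrak S)$ holds, and we set $M_{N,q}:=\Pi^{-1}(\Sigma_q(S))$ with $S$ given by Theorem \ref{thm:C}. Since $\Pi^{-1}(\Sigma_0)=C$, assertions (2) and (3) follow, and so does (1) for odd $N$.

If $N$ is even, $\Sigma_q(S)$ bounds a domain diffeomorphic to $B^3\times S^1$. Every principal circle bundle over this domain is trivial, so $M_{N,q}$ is diffeomorphic to $S^2\times S^1\times S^1$.

For the last assertion, for each odd $N$ we choose $q$ so large that the volume of $M_{N,q}$ exceeds $N-1$ times the volume of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Whenever $(\mathfrak S)$ holds with $w=1$, Theorem \ref{thm:C} gives the desired sequence, by letting $N\to\infty$ through odd integers and taking $q$ large in terms of $N$.

In the product $S^2\times S^2$ of unit spheres, let $t$ be the latitude on the second factor. Then $a=1$ and $b=\cos t$, so $V=1$. This settles the case $n=4$. The case $n=5$ is Theorem \ref{thm:A}. For $n\ge6$, we multiply both $S^2\times S^2$ and its hypersurfaces by the sphere $S^{n-4}$ of radius $\sqrt{n-5}$. The ambient product is Einstein with constant $1$. The hypersurfaces remain minimal and mutually isotopic, their volume is multiplied by a constant, and their index does not decrease.

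Finally, parametrize the ellipsoid by $(\cos s\,p,\,B\sin s\,e^{i\theta})$, with $p\in S^2$. Then $a=\cos s$, $b=B\sin s$ and $dt^2=(\sin^2s+B^2\cos^2s)\,ds^2$. The function $v=B\cos^2s\sin s$ is critical where $\cos^2s=2/3$, and there $\partial_s^2\log v=-6$. Hence
\[
V=\frac23\cdot\frac{6}{1/3+2B^2/3}=\frac{12}{1+2B^2},
\]
which lies in $(0,2)$ exactly when $B^2>5/2$.
\end{proof}

\begin{remark*}
For $B=1$, that is, for the Clifford hypersurface $S^1\times S^2$ in the round $S^4$, we get $V=4$. The two halves of the slice are then unstable, and the positivity of $g$ in Lemma \ref{lem:green}, which keeps the sheets apart, is lost. This is why the construction does not cover the round four-sphere.
\end{remark*}

\begin{thebibliography}{WWZ26}

\bibitem[Can26]{Can26} R. Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, preprint arXiv:2609.32001 (2026).

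\bibitem[CD05]{CD05} T. H. Colding and C. De Lellis, \emph{Singular limit laminations, Morse index, and positive scalar curvature}, Topology \textbf{44} (2005), 25--45.

\bibitem[CF20]{CF20} A. Carlotto and G. Franz, \emph{Inequivalent complexity criteria for free boundary minimal surfaces}, Adv. Math. \textbf{373} (2020), 107322.

\bibitem[CFS22]{CFS22} A. Carlotto, G. Franz, and M. B. Schulz, \emph{Free boundary minimal surfaces with connected boundary and arbitrary genus}, Camb. J. Math. \textbf{10} (2022); arXiv:2001.04920.

\bibitem[CM21]{CM21} O. Chodosh and C. Mantoulidis, \emph{Minimal hypersurfaces with arbitrarily large area}, Int. Math. Res. Not. IMRN (2021).

\bibitem[CS23]{CS23} A. Carlotto and M. B. Schulz, \emph{Minimal hypertori in the four-dimensional sphere}, Ars Inven. Anal. (2023); arXiv:2109.11768.

\bibitem[CS85]{CS85} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985), 387--394.

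\bibitem[CSW25]{CSW25} A. Carlotto, M. B. Schulz, and D. Wiygul, \emph{Disc stackings and their Morse index}, Adv. Nonlinear Stud. (2025).

\bibitem[CW83]{CW83} H. I. Choi and A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. \textbf{18} (1983), 559--562.

\bibitem[FL14]{FL14} A. Fraser and M. M.-c. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. \textbf{96} (2014), 183--200.

\bibitem[Fra22]{Fra22} G. Franz, \emph{Contributions to the theory of free boundary minimal surfaces}, Ph.D. thesis, ETH Zurich, 2022; arXiv:2208.12188.

\bibitem[FT26]{FT26} B. Firester and R. Tsiamis, \emph{New minimal surfaces in the sphere from capillary minimal cones}, preprint arXiv:2602.20124 (2026).

\bibitem[Hat]{Hat} A. Hatcher, \emph{Notes on basic 3-manifold topology}, lecture notes, Cornell University.

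\bibitem[HL71]{HL71} W.-Y. Hsiang and H. B. Lawson, Jr., \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. \textbf{5} (1971), 1--38.

\bibitem[Hsi83]{Hsi83} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem. I}, Ann. of Math. (2) \textbf{118} (1983), 61--73.

\bibitem[Hsi87]{Hsi87} W.-Y. Hsiang, \emph{On the construction of infinitely many congruence classes of imbedded closed minimal hypersurfaces in $S^n(1)$ for all $n\ge3$}, Duke Math. J. \textbf{55} (1987), 361--367.

\bibitem[Kap17]{Kap17} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

\bibitem[Ko25]{Ko25} D. Ko, \emph{Regularity of cohomogeneity two equivariant isotopy minimization problems and minimal hypersurfaces with large first Betti number on spheres}, preprint arXiv:2512.12322 (2025).

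\bibitem[KY10]{KY10} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. \textbf{132} (2010), 257--295.

\bibitem[KZ24]{KZ24} N. Kapouleas and J. Zou, \emph{Minimal hypersurfaces in $\mathbb S^4(1)$ by doubling the equatorial $\mathbb S^3$}, preprint arXiv:2405.18283 (2024).

\bibitem[QWZ26]{QWZ26} Z. Qin, T. Wang, and X. Zhou, \emph{Chern's spherical Bernstein problem in odd dimensions}, preprint arXiv:2612.11652 (2026).

\bibitem[Tom87]{Tom87} P. Tomter, \emph{The spherical Bernstein problem in even dimensions and related problems}, Acta Math. \textbf{158} (1987), 189--212.

\bibitem[Wan26]{Wan26} T. Wang, \emph{Embedded minimal $S^1$-bundles in $\mathbb S^4$}, preprint arXiv:2606.31091 (2026).

\bibitem[Wiy20]{Wiy20} D. Wiygul, \emph{Minimal surfaces in the 3-sphere by stacking Clifford tori}, J. Differential Geom. \textbf{114} (2020), 467--549.

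\bibitem[WWZ26]{WWZ26} T. Wang, Z. Wang, and X. Zhou, \emph{Equivariant min-max theory and the spherical Bernstein problem in $\mathbb S^4$}, preprint arXiv:2602.03984 (2026).

\bibitem[YY80]{YY80} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 55--63.

\end{thebibliography}

\end{document}
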